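# Bounded Sobolev Norms for the Quantum Kicked Rotor at Every Diophantine Period

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction and statement of the theorem
2. The Floquet operator and its asymptotic velocity
3. Some estimates on determinants
4. Continuation of resonances in the coupling constant
5. Bounds on Sobolev norms

## 1. Introduction and statement of the theorem

The quantum kicked rotor is the time dependent linear Schrödinger equation
$$i\partial_tu=-\Delta u+\kappa V(x)\sum_{j\in\mathbb Z}\delta(t-jT)\,u,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z.\tag{1.1}$$
Here $V$ is real valued and real analytic, the standard choice being $V=\cos x$, and $\kappa\in\mathbb R$. The solution is multiplied by $e^{-i\kappa V}$ at the times $jT$ and evolves freely in between. The Floquet operator is therefore $U=e^{iT\Delta}e^{-i\kappa V}$. The period $T>0$ is fixed and Diophantine: for some $c>0$ and $\tau\ge1$,
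$$|e^{iqT}-1|\ge c|q|^{-\tau}\qquad(q\in\mathbb Z\setminus\{0\}).\tag{1.2}$$
This holds when $T/2\pi$ is the golden mean or any other algebraic irrational, and when $T=1$.

**Theorem.** *Assume (1.2).*

*(i) There is a set $\mathcal E\subset\mathbb R$ of Hausdorff dimension zero with the following property. For $\kappa\notin\mathcal E$, the operator $U$ has pure point spectrum, its eigenfunctions have exponentially decaying Fourier coefficients, and for every $s>0$*
$$\sup_{t\in\mathbb R}\|u(t)\|_{H^s}\le C_{s,\kappa}\|u(0)\|_{H^s}.\tag{1.3}$$

*(ii) For every $\kappa\in\mathbb R$ and $s>0$,*
$$\|u(t)\|_{H^s}\le C_{s,\kappa}[\log(|t|+2)]^{33\tau s}\|u(0)\|_{H^s}.\tag{1.4}$$

*Remark.* There is no smallness condition, and no Diophantine period is excluded. De Bièvre and Forni [DF] call dynamical localization for a quadratic irrational and large coupling the main open problem on the kicked rotor. Part (i) proves it outside a set of couplings of dimension zero. We do not decide whether $\mathcal E$ can be taken empty, or whether a prescribed $\kappa$ belongs to it.

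For bounded potentials that are smooth in space and time, Bourgain [B1] bounded the Sobolev norms by $t^\epsilon$. Wang [W] lowered this to a power of $\log t$ for analytic potentials on the circle, by localizing approximate Floquet eigenfunctions. These arguments use the growing gaps of $\{n^2\}$, which a potential regular in time cannot bridge. A kick contains all time frequencies with equal strength, so the gaps are of no help for (1.1).

Saturation of the energy in (1.1) was found numerically in [CCIF] and related to Anderson localization in [FGP]. Some arithmetic condition is needed. Rational $T/2\pi$ can give ballistic growth [IS], and Liouville values can give continuous spectrum [CG, DF].

Bourgain [B2] proved localization for small $\kappa$ after removing a set of periods of small measure. A version for small $\kappa$ and almost every period is stated in [J, Theorem 15]. Shi and Wen [SW] recently treated the lattice operator coming from the reduction of [FGP] at all couplings, for almost every frequency and phase; see also [A]. Related results are [Kr, CW] for five-diagonal unitary matrices and [LPW] for dynamical bounds over the skew shift. The localization theorems among these discard an unspecified set of frequencies or phases. For (1.1) with a given $T$, the only parameter left is $\kappa$, and differences of quasi-energies are not monotone in it.

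The proof has three parts. In sect. 2 we embed $U$ in a family over the skew shift and show that its asymptotic velocity vanishes for every $\kappa$. This combines the reflectionless property behind Kotani theory [Ko] with a complexification in the spirit of Herman [H].

In sect. 3 we deduce that finite volume Green's functions decay unless the quasi-energy is very close to an eigenvalue. Weyl sums enter here, as they do in [SW]. This already gives (1.4).

Sect. 4 is the main step. Suppose that two boxes nearly share an eigenvalue for many $\kappa$. We continue this coincidence along the Riemann surface of the eigenvalues back to $\kappa=0$, where (1.2) forbids it. The model is Thomas's exclusion of flat bands [Th]. Here, however, the coincidence is only approximate, and the surface has too many sheets for it to survive direct continuation. It does survive for boxes with few internal resonances, which we call thin. A box that is not thin must then contain many smaller boxes that are not thin. The resulting tree has more leaves than a semi-algebraic count, of the kind introduced in [BG], allows. The theorem is derived in sect. 5.

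## 2. The Floquet operator and its asymptotic velocity

We work with Fourier coefficients, in $\ell^2(\mathbb Z)$. Then $V$ and $K=e^{-i\kappa V}$ are convolutions with exponentially decaying kernels. For $(\varphi,y)\in\mathbb T^2$ put
$$U=U(\varphi,y)=DK,\qquad D=\operatorname{diag}\big(e^{i(\varphi+yn-Tn^2)}\big).\tag{2.1}$$
The Floquet operator of (1.1) is $U(0,0)$. Let $\hat n$ be multiplication by $n$, and let $P_+,P_-$ be the projections onto $n\ge1$ and $n\le0$.

The first lemma excludes waves that cross the origin without any reflection.

**Lemma 2.1.** *For almost every $y$ the following holds for $U=U(0,y)$. If the spectral measure of $\psi$ has a bounded density and*
$$\liminf_{t\to+\infty}\|P_+U^{-t}\psi\|=\liminf_{t\to+\infty}\|P_-U^t\psi\|=0,\tag{2.2}$$
*then $\psi=0$.*

*Proof.* The operator $H=P_+KP_-$, from $\operatorname{Ran}P_-$ to $\operatorname{Ran}P_+$, is trace class. We claim that $\|H\|<1$. Otherwise, by compactness, some $f\ne0$ in $\operatorname{Ran}P_-$ has $Kf\in\operatorname{Ran}P_+$. Splitting the Fourier series of $V$ gives $e^{-i\kappa V}=k_+k_-$, where $k_+^{\pm1}$ have only nonnegative frequencies and $k_-^{\pm1}$ only nonpositive ones. Then $k_-f=k_+^{-1}Kf$ lies in both ranges, so $f=0$, a contradiction.

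Let $H=O|H|$ be the polar decomposition, and set $C_-=|H|^{1/2}$, $C_+=|H|^{1/2}O^*$. These operators are Hilbert–Schmidt, with $H=C_+^*C_-$ and $C_\pm C_\pm^*=|H|$. On $\operatorname{Ran}P_\pm$ define $R_\pm=(1+C_\pm^*C_\pm)^{-1}$ and
$$A_+(w)=P_+KP_+D\,w^{|2\hat n-1|},\qquad A_-(w)=P_-K^*P_-D^*\,w^{|2\hat n-1|}.$$
We have $\|A_\pm(w)\|\le|w|$ for $|w|\le1$. For $|w|<1$ put
$$G_\pm(w)=C_\pm\big(1+C_\pm^*C_\pm-A_\pm(w)\big)^{-1}C_\pm^*=\sum_{s\ge0}C_\pm\big(R_\pm A_\pm(w)\big)^sR_\pm C_\pm^*.\tag{2.3}$$
If $(1+C_\pm^*C_\pm-A_\pm)f=C_\pm^*g$, pairing with $f$ gives $\|C_\pm f\|^2\le\operatorname{Re}\langle C_\pm f,g\rangle$. This says that $\|1-2G_\pm\|\le1$. Hence $1-G_+-G_-$ is a contraction. Its Fredholm determinant $\Theta(w)$ is holomorphic, bounded by $1$, and satisfies
$$\|(1-G_+-G_-)g\|\ge|\Theta(w)|\,\|g\|,\qquad\Theta(0)=\det\frac{1-|H|}{1+|H|}>0.\tag{2.4}$$

Along almost every radius, $\Theta$ therefore has a nonzero limit, and the bounded holomorphic functions $G_\pm$ have strong limits [NF, Ch. V]. Replacing $w$ by $e^{i\vartheta}w$ has the same effect on both $A_+$ and $A_-$ as replacing $(\varphi,y)$ by $(\varphi-\vartheta,y+2\vartheta)$. By Fubini, for almost every $(\varphi,y)$ the strong limits $G_\pm(1)$ exist and
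$$1-G_+(1)-G_-(1)\quad\text{is injective.}\tag{2.5}$$
Fix $y$ such that this holds for almost every $\varphi$. The $s$-th term of (2.3) depends on $\varphi$ through the factor $e^{\pm is\varphi}$, and it is strongly continuous for $0\le w\le1$. By dominated convergence, (2.3) with $w=1$ is the Fourier series of $G_\pm(1)$ in $\varphi$.

Now let $\psi$ be as in the statement, and write $A_\pm$ for $A_\pm(1)$ at $\varphi=0$. Put
$$f_+^t=P_+KU^t\psi,\qquad f_-^t=P_-U^t\psi,\qquad g^t=C_+f_+^t+C_-f_-^t.$$
The bounded density gives $\sum_t|\langle e,U^t\psi\rangle|^2\le C\|e\|^2$ for every $e$. Hence $\sum_t\|C_\pm f_\pm^t\|^2<\infty$. From $U=DK$,
$$f_+^t=A_+f_+^{t-1}+Hf_-^t,\qquad f_-^t=A_-f_-^{t+1}+H^*f_+^t.$$
Equivalently,
$$f_\pm^t=R_\pm A_\pm f_\pm^{t\mp1}+R_\pm C_\pm^*g^t.\tag{2.6}$$
Iterate (2.6). By (2.2), the remainders tend to zero along a subsequence. With $\hat g(\varphi)=\sum_te^{it\varphi}g^t$, Parseval's identity then gives
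$$\sum_te^{it\varphi}C_\pm f_\pm^t=G_\pm(1)\hat g.$$
Adding the two identities and using (2.5), we get $g=0$. Then (2.6) and (2.2) give $f_\pm^t=0$ for all $t$, so $\psi=0$. $\square$

The next fact is known in the theory of trace class commutators. We include a proof.

**Lemma 2.2.** *Let $W$ be unitary with purely singular spectrum on a separable Hilbert space. If $Y$ is bounded and $W^*YW-Y$ is trace class, then $\operatorname{tr}(W^*YW-Y)=0$.*

*Proof.* The trace is additive over orthogonal reducing subspaces. So we may assume that $W$ is multiplication by $z$ on $L^2(\mu)$, with $\mu$ carried by a compact null set. Cover this set by finitely many disjoint arcs $I_j$ of total length at most $\eta$. Let $e_j$ be the normalized indicators of those of positive $\mu$-measure. For $z_j\in I_j$ we have $\|We_j-z_je_j\|\le|I_j|$, so
$$\sum_j|\langle e_j,(W^*YW-Y)e_j\rangle|\le2\eta\|Y\|.$$
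The projection onto the span of the $e_j$ tends strongly to $1$ as $\eta\to0$. $\square$

Call a bounded measurable family $F(\varphi,y)$ *covariant* if shifting both matrix indices by $1$ amounts to applying the skew shift
$$(\varphi,y)\mapsto(\varphi+y-T,\ y-2T).\tag{2.7}$$
Such families form a $*$-algebra containing $U$. The average $\mathcal T(F)$ over $\mathbb T^2$ of the $(0,0)$ entry is a trace on it. Put $\|F\|_{\mathcal T}^2=\mathcal T(F^*F)$.

For integers $t\neq0$, the mean velocity is $v_t=(U^{-t}\hat nU^t-\hat n)/t$. Then $v_1=K^*[\hat n,K]=-\kappa V'$, and for $t>0$
$$v_t=\frac1t\sum_{s=0}^{t-1}U^{-s}v_1U^s,\qquad v_{-t}=\frac1t\sum_{s=1}^tU^sv_1U^{-s}.\tag{2.8}$$
These families are covariant, independent of $\varphi$, and bounded by $\|v_1\|$.

**Lemma 2.3.** *$\|v_{2^k}\|_{\mathcal T}\to0$ as $k\to\infty$, uniformly for bounded $\kappa$.*

*Proof.* By von Neumann's ergodic theorem, $v_t$ and $v_{-t}$ have a common limit $v_\infty$ in $\|\cdot\|_{\mathcal T}$. Along a subsequence, both converge strongly for almost every $y$. The limit is bounded, self-adjoint and covariant, and it commutes with $U$. Let $\Pi=1_{(0,\infty)}(v_\infty)$.

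Along the subsequence, in both time directions, $t^{-1}U^{-t}\hat nU^t\to v_\infty$ on the domain of $\hat n$. The convergence thus holds in the strong resolvent sense. Apply continuous cutoffs equal to $1$ on $(-\infty,0]$ and to $0$ on $[\eta,\infty)$, and let $\eta\to0$. This shows that every $\psi\in\operatorname{Ran}\Pi$ satisfies (2.2).

By Lemma 2.1, $U$ is purely singular on $\operatorname{Ran}\Pi$ for almost every $y$. Since $K^*[P_+,K]=U^*P_+U-P_+$, Lemma 2.2 gives
$$\operatorname{tr}\big(\Pi K^*[P_+,K]\big)=0.$$
The average of the left side is $\mathcal T(\Pi K^*[\hat n,K])$. Indeed, $\Pi K^*$ is covariant, and the sum of $1_{l>0}-1_{n>0}$ over simultaneous translates of $l,n$ is $l-n$.

By (2.8), we conclude that $\mathcal T(\Pi v_\infty)=\mathcal T(\Pi v_1)=0$. Also $\mathcal T(v_\infty)=\mathcal T(v_1)=0$. Hence $\mathcal T(|v_\infty|)=0$ and $v_\infty=0$.

Finally, $\|v_t\|_{\mathcal T}$ is continuous in $\kappa$, and $\|v_{2t}\|_{\mathcal T}\le\|v_t\|_{\mathcal T}$. Dini's theorem gives the uniformity. $\square$

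## 3. Some estimates on determinants

Fix $\kappa_*>0$. Unless stated otherwise, $\kappa\in[0,\kappa_*]$. A *box* is a finite interval $B\subset\mathbb Z$, and its length is its cardinality. Let $D_B,V_B$ be the compressions of $D,V$ to $B$, and define
$$U_B=D_Be^{-i\kappa V_B},\qquad Q_B(z,\kappa)=\det(z-U_B).$$
The matrix $U_B$ is entire in $\kappa$, unitary for real $\kappa$, and has norm at most $e^{\|V\||\operatorname{Im}\kappa|}$. Constants, and the meaning of "large", are uniform in $\kappa,\varphi,y$ and in the position of the boxes. We write $\operatorname{adj}$ for the adjugate matrix.

**Lemma 3.1.** *For sufficiently small $\epsilon>0$, with $\delta=\epsilon/50$, and for $N=|B|$ large,*
$$|\operatorname{adj}(z-U_B)(m,n)|\le e^{-\epsilon|m-n|+\delta N}\qquad(|z|\le e^{\delta/2}).\tag{3.1}$$

*Proof.* By Lemma 2.3, fix $t$ with $\|v_t\|_{\mathcal T}\le1/200$. The family $Y=t^{-1}\sum_{s=1}^{t-1}sv_s$ satisfies $U^*YU-Y=v_t-v_1$. A superscript $\epsilon$ will denote conjugation by $e^{\epsilon\hat n}$, so that $U^\epsilon=De^{-i\kappa V^\epsilon}$. Expanding in $\epsilon$,
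$$e^{\epsilon Y}U^\epsilon e^{-\epsilon Y}=U(1+F),\qquad F=\epsilon v_t+O(\epsilon^2),$$
where $F$ is independent of $\varphi$. For small $\epsilon$, we have $\|F\|_{\mathcal T}\le\delta/2$. With $\rho=e^{-\delta/2}$, put
$$Z=(1-\rho U)^{-1}e^{\epsilon Y}(1-\rho U^\epsilon)e^{-\epsilon Y}=1-\sum_{k\ge1}\rho^kU^kF.$$
The terms are distinct Fourier modes in $\varphi$. Hence
$$\|Z\|_{\mathcal T}^2=1+\frac{\|F\|_{\mathcal T}^2}{e^\delta-1}\le1+\frac\delta4.$$

Define $Z_B$ by the first formula for $Z$, using $U_B$, $U_B^\epsilon$ and the compression $Y_B$. The families $D,V,V^\epsilon,Y$ and their adjoints have continuous entries that decay exponentially off the diagonal. So the trace of a fixed product of their compressions is, up to $O(1)$, a Birkhoff sum for (2.7). This map is uniquely ergodic [F]. The normalized trace therefore converges uniformly to $\mathcal T$ of the product. The same holds for norm convergent power series. As $\mathcal T(U^k)=0$ for $k\ge1$, we obtain
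$$\|Z_B\|_{HS}^2\le(1+\delta/4+o(1))N,\qquad\log|\det(1-\rho U_B)|=o(N).$$

The norm of $\operatorname{adj}Z_B$ is the product of the $N-1$ largest singular values of $Z_B$. Since $s\le e^{(s^2-1)/2}$, it is at most $e^{\delta N/8+o(N)}$. From
$$1-\rho U_B^\epsilon=e^{-\epsilon Y_B}(1-\rho U_B)Z_Be^{\epsilon Y_B},$$
the same bound follows for $\operatorname{adj}(1-\rho U_B^\epsilon)$.

Absorbing $\arg z$ into $\varphi$ gives $\|\operatorname{adj}(z-U_B^\epsilon)\|\le e^{\delta N}$ on $|z|=1/\rho$. The maximum principle extends this to the disc. The $(m,n)$ entry of this matrix is $e^{\epsilon(m-n)}\operatorname{adj}(z-U_B)(m,n)$. The same argument with $-\epsilon$ completes the proof. $\square$

We fix such an $\epsilon\le1$ with $\sum_ne^{3\epsilon|n|}|\hat V(n)|<\infty$, and put $\sigma=1/(33\tau)$.

**Lemma 3.2.** *Let $N=|B|$ be large. For $|z|\ge1$,*
$$\log|Q_B(z,\kappa)|\ge-N^{1-\sigma}\log\frac{4|z|}{\operatorname{dist}(z,\operatorname{spec}U_B)}.\tag{3.2}$$
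*For complex $\kappa$ within distance $h\le1$ of $[0,\kappa_*]$, and $|z|\le e^{h\|V\|}$,*
$$\log|Q_B(z,\kappa)|\le N^{1-\sigma}+ChN.\tag{3.3}$$

*Proof.* First let $\kappa$ be real and bounded. Let $F_k(y)$ be the $(0,0)$ entry of $U(0,y)^k$. We have $\partial_yU=i\hat nU$ and $\|\hat nU^j\delta_0\|\le Cj$, where $\delta_n$ denotes the standard basis. So $|F_k'|\le Ck^2$, and the Fourier coefficients of $F_k$ have $\ell^1$ norm at most $Ck^2$.

Decoupling $B$ from its complement changes $V$, hence $U$, by $O(1)$ in trace norm. By covariance,
$$\operatorname{tr}U_B^k=\sum_{n\in B}e^{ik(\varphi+yn-Tn^2)}F_k(y-2Tn)+O(k).$$
Weyl's inequality [M, Ch. 3] states that if $|\omega-p/q|\le q^{-2}$ with $(p,q)=1$ and $q\le N$, then
$$\Big|\sum_{n\in B}e^{2\pi i(\omega n^2+\xi n)}\Big|\le C\big(Nq^{-1/2}+(N\log N)^{1/2}\big).$$
For $\omega=-kT/2\pi$, Dirichlet's theorem and (1.2) provide such a $q$ with $kq\ge cN^{1/\tau}$. Therefore
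$$|\operatorname{tr}U_B^k|\le Ck^3N^{1-1/(3\tau)}.$$

Let $w_j$ be the eigenvalues of $U_B/z$, and let $a=N^{-1/(15\tau)}$. Expanding in power series gives, for $0\le\rho\le1-a$,
$$\Big|\sum_j\log|1-\rho w_j|\Big|\le CaN,\qquad\sum_j\operatorname{Re}\frac1{1-\rho w_j}\le2N.\tag{3.4}$$
In the second sum take $\rho=1-\sqrt a$. All its terms are positive, and those with $|1-w_j|\le\sqrt a$ are at least $1/(4\sqrt a)$. There are thus at most $8\sqrt aN$ such $j$.

In the first sum take $\rho=1-a$, and use $|1-\rho w_j|\le|1-w_j|+a$. With $\eta=\min_j|1-w_j|$, this gives
$$\sum_j\log|1-w_j|\ge-CaN-\sqrt aN-8\sqrt aN\log(4/\eta).$$
This proves (3.2).

For $|z|=1$, the inequality $|1-w_j|\le\rho^{-1/2}|1-\rho w_j|$ and (3.4) give $\log|Q_B|\le N^{1-\sigma}$. For bounded complex $\kappa$ we have $\log|Q_B|\le CN$. The two constants theorem in a half disc gives (3.3) for $|z|=1$. Since $Q_B$ has degree $N$ in $z$, (3.3) follows in general. $\square$

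Call $B$ *good* at $(z,\kappa)$ if $|Q_B(z,\kappa)|\ge e^{-\delta|B|}$, and *bad* otherwise. Write
$$\operatorname{gap}(B,B';\kappa)=\operatorname{dist}(\operatorname{spec}U_B,\operatorname{spec}U_{B'}).$$
By (3.2), if two boxes of large length $N$ are bad at the same $z$, with $|z|=1$, then
$$\operatorname{gap}(B,B';\kappa)\le8e^{-\delta N^\sigma}.\tag{3.5}$$
For $B\subset\Lambda$, the *core* of $B$ in $\Lambda$ consists of the $m\in B$ with $\operatorname{dist}(m,\Lambda\setminus B)\ge|B|/5$. For large $N\le|\Lambda|$, every subinterval of $\Lambda$ of length at most $N/2$ lies in the core of a box of length $N$.

**Lemma 3.3.** *Let $\Lambda$ be a box or $\mathbb Z$. Let $B\subset\Lambda$ have large length $N$ and be good at $z$, with $|z|\le e^{\delta/2}$. Suppose $\sum_ne^{-\epsilon|n|}|\psi(n)|<\infty$. Then for $m$ in the core of $B$,*
$$|\psi(m)|\le Ce^{2\delta N}\|(z-U_\Lambda)\psi\|_{\ell^2(B)}+Ce^{-8\delta N}\sum_j\sum_ne^{-\epsilon|j-n|}|\psi(n)|,\tag{3.6}$$
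*where $j$ runs over the at most two points of $\Lambda\setminus B$ adjacent to $B$.*

*Proof.* Let $P_B$ be the restriction to $B$, and $\Gamma=P_BU_\Lambda-U_BP_B$. Duhamel's formula for $V_\Lambda$ and $V_B\oplus V_{\Lambda\setminus B}$ gives
$$|\Gamma(l,n)|\le C\sum_je^{-2\epsilon|l-j|-2\epsilon|j-n|}.$$
We have $(z-U_B)P_B\psi=P_B(z-U_\Lambda)\psi+\Gamma\psi$. By (3.1), $|(z-U_B)^{-1}(m,l)|\le e^{-\epsilon|m-l|+2\delta N}$. Finally, $\epsilon|m-j|\ge10\delta N$. $\square$

We will use the following consequence repeatedly.

**(L)** *Let $\Lambda$ be a large box, $\log^2|\Lambda|\le N\le|\Lambda|$, and $|z|=1$. Let $\psi$ be a normalized eigenvector of $U_\Lambda$ with eigenvalue within $e^{-N}$ of $z$. Then $|\psi|\le1/|\Lambda|$ on the core of every sub-box of length $N$ that is good at $z$. In particular, a sub-box of length $N$ whose core contains a maximum point of $|\psi|$ is b&#97;d at $z$.*

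## 4. Continuation of resonances in the coupling constant

In this section $|E|$ denotes the Lebesgue measure of a set of parameters.

**Proposition.** *Let $p>0$ and $0<\beta<1$. If $M$ is large and two boxes of length $M$ satisfy $\operatorname{gap}(B,B';0)\ge M^{-p}$, then*
$$\big|\{\kappa\in[0,\kappa_*]:\operatorname{gap}(B,B';\kappa)\le e^{-M^\beta}\}\big|\le e^{-\log^2M}.\tag{4.1}$$

*A Harnack inequality on branched coverings*

Let $\kappa:S\to\mathbb C$ be a finite branched covering, possibly disconnected. Let $I$ be a real interval of length $h$, and $\Omega$ the concentric disc of radius $h$. Let $\mathcal F$ be the class of nonnegative Lipschitz superharmonic functions on $\kappa^{-1}(\Omega)$. For $E\subset I$ of positive measure, and a measurable $X\subset S$ lying over $E$, put
$$L(E)=\log\frac{4h}{|E|},\qquad\langle f\rangle_{X,E}=\frac1{|E|}\int_E\sum_{q\in X,\ \kappa(q)=s}f(q)\,ds.$$
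The constant in the next lemma does not depend on the number of sheets.

**Lemma 4.1.** *There is an absolute constant $0<c_0<1$ with the following property. Let $X,X'$ lie over $E,E'\subset I$. Suppose there are finitely many functions $\phi\in\mathcal F$ such that:*

- *each is at least $1$ at all points over $E'$ that are not in $X'$;*
- *their minimum is at most $c_0/L(E')$ on $X$.*

*Then for every $f\in\mathcal F$,*
$$\langle f\rangle_{X',E'}\ge\frac{c_0}{L(E)}\langle f\rangle_{X,E}.\tag{4.2}$$

*Proof.* With $c$ a small absolute constant, put
$$\mu_E=\frac{c\,1_E\,ds}{|E|L(E)},\qquad\mu=\mu_E+\mu_{E'},\qquad\chi=\frac{d\mu_{E'}}{d\mu},$$
and lift these to all sheets. For $F\in L^2(\mu)$, let $v=\mathcal PF\in H_0^1(\kappa^{-1}(\Omega))$ solve $-\Delta v+v\mu=F\mu$.

The operator $\mathcal P$ is self-adjoint on $L^2(\mu)$ and preserves positivity. Testing against $(\mathcal Pf-f)_+$ shows that $\mathcal Pf\le f$ for $f\in\mathcal F$. By conformal invariance, $\mathcal P\chi$ is the lift of the solution $v$ of the same problem in $\Omega$.

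On $I\times I$, the Green's function $g(s,t)$ of $\Omega$ is comparable to $\log(2h/|s-t|)$. So the potential $g\mu$ is at most $Cc$ on $I$, and
$$g(s,r)g(r,t)\le Cg(s,t)\big(g(s,r)+g(r,t)\big)\qquad(s,r,t\in I).$$
We have $v=g\mu_{E'}-g(v\mu)$ and $0\le v\le g\mu_{E'}$. For small $c$, it follows that $v\ge\frac12g\mu_{E'}\ge2c_0/L(E')$ on $I$.

Each $\phi$ satisfies $\chi\le\chi1_{X'}+\phi$ and $\mathcal P\phi\le\phi$. Therefore $\mathcal P(\chi1_{X'})\ge c_0/L(E')$ on $X$, and
$$\int_{X'}f\,d\mu_{E'}\ge\int(\mathcal Pf)\,\chi1_{X'}\,d\mu=\int f\,\mathcal P(\chi1_{X'})\,d\mu\ge\frac{c_0}{L(E')}\int_Xf\,d\mu_E.$$
This is (4.2). $\square$

*Thin boxes*

Put
$$\alpha=\sigma^2/8,\qquad\gamma=\sigma\alpha/300.$$
We use a large integer $\nu$, depending only on $\tau$ and fixed in (4.6). We also use a small $\ell\le1/2$, chosen after $\nu$ in Lemma 4.3, such that $\kappa_*/\ell$ is an integer. Let $J\subset[0,\kappa_*]$ be any interval with $\ell\le|J|\le2\ell$.

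The *children* of a box $B$ of length $M$ are all its sub-boxes of length $d=\lfloor M^\gamma\rfloor$. For large $M$ there is an integer $s_B$ such that the diagonal entries of $D$ satisfy
$$|D_n-D_{n'}|\ge M^{-3\tau-2}\qquad(n,n'\in B,\ n\ne n',\ n+n'\ne s_B).\tag{4.3}$$
To see this, note that $D_n/D_{n'}=e^{i(n-n')(y-T(n+n'))}$. Suppose that two pairs $(n,n')$, $(m,m')$ with different sums violate the bound. Eliminating $y$ gives $|e^{iqT}-1|\le2M^{-3\tau-1}$ for
$$q=(n-n')(m-m')(n+n'-m-m').$$
As $0<|q|\le2M^3$, this contradicts (1.2).

Two children $b,b'$ are *related* if $b'$ meets $b$ or its mirror image $s_B-b$. Each child is related to at most $4d$ children.

Call $B$ *$\theta$-thin* if there are sets $\mathcal Z_B\subset J$ and $\mathcal A_B\subset B$, with $|\mathcal Z_B|\le\theta$ and $\#\mathcal A_B\le d^8$, such that for all $\kappa\in J\setminus\mathcal Z_B$ and $|z|=1$:

- **(T1)** the children that are bad at $(z,\kappa)$ are covered by $\nu+2$ intervals of length $3d$;
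- **(T2)** any two of them are either related or both contained in $\mathcal A_B$.

Let $B_1,B_2$ be $\theta$-thin boxes of large length $M$, and let $\mathcal Z=\mathcal Z_{B_1}\cup\mathcal Z_{B_2}$. Let $S$ be the normalization of the curve
$$\{(z_1,z_2,\kappa):Q_{B_1}(z_1,\kappa)=Q_{B_2}(z_2,\kappa)=0\}.$$
Fix sites $n_j\in B_j$. Let $\mathcal A_j^*$ be the union of $\mathcal A_{B_j}\cup\{n_j\}$ and its mirror image, and put $r_0=d^{3/\sigma}$.

For $E\subset J\setminus\mathcal Z$, let $X_i(E)$ be the set of points of $S$ over $E$ with the following property: for $j=1,2$, all children of $B_j$ that are bad at $(z_j,\kappa)$ lie in the $9(i+1)r_0$-neighborhood of $\mathcal A_j^*$. By (T2), a point over $E$ belongs to $X_0(E)$ as soon as each $n_j$ lies in a bad child.

By (L), the eigenvectors belonging to a point of $X_i(E)$ have at least half of their squared norm in these neighborhoods. By orthogonality, the number of possible $z_j$ is at most twice the size of the neighborhood. For $i\le\log^2M$ this is at most $d^{15/\sigma}$. Thus
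$$X_i(E)\ \text{has at most }M^{\alpha/10}\text{ points over almost every }\kappa\qquad(i\le\log^2M).\tag{4.4}$$

**Lemma 4.2.** *There is $c_1>0$, depending on $\nu$, such that the following holds. If $E,E'\subset(I\cap J)\setminus\mathcal Z$ and*
$$(h+1/d)\,L(E')\log M\le c_1,$$
*then (4.2) holds with $X=X_i(E)$ and $X'=X_{i+1}(E')$.*

*Proof.* Let $q\in X_i(E)$. By (T1), the children of $B_j$ that are bad at $q$ lie in a union $Y_j$ of at most $\nu+2$ intervals of length $3d$. We may assume that each of these intervals meets a bad child.

For $r=2^kr_0$, $k\ge0$, cover the sites of $B_j$ at distance in $[4r,8r)$ from $Y_j$ by the cores of $C\nu$ boxes of length $\lceil r\rceil$ disjoint from $Y_j$. This gives at most $C\nu\log M$ boxes $W$ in all.

Every sub-box of length $d$ of such a $W\subset B_j$ is good at $q$. By (L), $\operatorname{dist}(z_j,\operatorname{spec}U_W)>e^{-d}$ at $q$. By (3.2), $\log|Q_W|\ge-|W|/d$ there. Define
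$$\phi=\min\Big(1,\ \frac1\delta\sum_W\Big(Ch+\frac1d-\frac{\log|Q_W(z_j,\kappa)|}{|W|}\Big)\Big).$$
By (3.3), each summand is nonnegative over $\Omega$, so $\phi\in\mathcal F$. For small $c_1$, we have $\phi(q)\le c_0/L(E')$.

Now let $q'$ be a point over $E'$ with $\phi(q')<1$. Then all the boxes $W$ are good at $q'$. By (L), an eigenvector of $U_{B_j}$ at $q'$ has its maximum within $8r_0$ of $Y_j$, and this maximum point lies in a child that is bad at $q'$.

By (T2), the largest distance from a site of a bad child to $\mathcal A_j^*$ has increased by at most $8r_0+5d\le9r_0$ in passing from $q$ to $q'$. So $q'\in X_{i+1}(E')$. Only finitely many $\phi$ occur, and Lemma 4.1 applies. $\square$

**Lemma 4.3.** *The following holds for sufficiently small $\ell$, large $M$, and $\theta\le e^{-\log^3M}$. Let $B_1,B_2$ be boxes of length $M$.*

*(a) Suppose that both are $\theta$-thin, and that $\operatorname{gap}(B_1,B_2;\kappa)>e^{-M^{\alpha/2}}$ on a set $E^*\subset J$ with $|E^*|\ge e^{-\log^2M}$. Then*
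$$\big|\{\kappa\in J\setminus\mathcal Z:\operatorname{gap}(B_1,B_2;\kappa)\le e^{-M^\alpha}\}\big|\le e^{-M^\gamma}.$$

*(b) Suppose only that $B_1$ is $\theta$-thin. Assume that for $\kappa$ in a subset of $J\setminus\mathcal Z_{B_1}$ of measure at least $e^{-M^\gamma}$, the two boxes are bad at a common point of the unit circle. Then there is a box $b\subset B_2$ of length $N=\lfloor M^{\sigma/2}\rfloor$ with*
$$\big|\{\kappa\in J:\operatorname{gap}(B_1,b;\kappa)\le\tfrac12e^{-M^\alpha}\}\big|\ge M^{-2}.$$

*Proof.* (a) Suppose not, and let
$$f=\min\Big(M^\alpha,\ \log\frac4{|z_1-z_2|}\Big).$$
Divide $J$ into equal intervals of length between $c_1/(40\log M)$ and $c_1/(20\log M)$. By (L) and the pigeonhole principle, we can choose $n_1,n_2$, one of these intervals $I_1$, and $E_0\subset I_1\setminus\mathcal Z$, such that
$$|E_0|\ge M^{-3}e^{-M^\gamma},\qquad\langle f\rangle_{X_0(E_0),E_0}\ge M^\alpha.$$

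Form a chain $I_1,I_2,\dots,I_k$ as follows. First pass through adjacent intervals to the one containing the largest part of $E^*\setminus\mathcal Z$. Then halve repeatedly, keeping the half with the larger part, until the length is at most $\log^{-4}M$. Thus
$$k\le C\ell c_1^{-1}\log M+C\log\log M.$$
Put $E_i=I_i\setminus\mathcal Z$ for $1\le i\le k$, and $E_{k+1}=E^*\cap E_k$. Then $|E_{k+1}|\ge e^{-2\log^2M}$.

Apply Lemma 4.2 to each consecutive pair $E_i,E_{i+1}$. We use $I=I_1$ in the first step, $I=I_i\cup I_{i+1}$ in the intermediate steps, and $I=I_k$ in the last. Its hypothesis holds each time, because
$$L(E_i)\le3\quad(1\le i\le k),\qquad L(E_{k+1})\le3\log^2M.$$
Also $L(E_0)\le2M^\gamma$. Choose $\ell$ so small that $(c_0/3)^{k+1}\ge M^{-\alpha/10}$ for large $M$. This choice depends only on $c_0$ and $c_1$. We obtain
$$\langle f\rangle_{X_{k+1}(E_{k+1}),E_{k+1}}\ge M^{9\alpha/10-\gamma}.$$
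But $f\le2M^{\alpha/2}$ over $E^*$. By (4.4), the left side is at most $2M^{3\alpha/5}$, a contradiction.

(b) Use the surface of the pair $(B_1,B_1)$. For each $\kappa$ in the given set, (3.5) and (L) show that some $b\subset B_2$ of length $N$ is bad at an eigenvalue $z_1$ of $U_{B_1}$. Put
$$f=\min\big(\delta N,\ 2N^{1-\sigma}-\log|Q_b(z_1,\kappa)|\big).$$
By (3.3), $f\in\mathcal F$ when $h=1/M$.

By the pigeonhole principle, we can fix $b$, $n_1=n_2$, an interval $I\subset J$ of length $1/M$, and $E\subset I\setminus\mathcal Z$, such that $L(E)\le2M^\gamma$ and $\langle f\rangle_{X_0(E),E}\ge\delta N$. Lemma 4.2, with $E'=I\setminus\mathcal Z$, gives
$$\langle f\rangle_{X_1(E'),E'}\ge cNM^{-\gamma}.$$

Since $N^{\sigma/2}\sim M^{2\alpha}$, (4.4) shows that the points where $f\le3N^{1-\sigma/2}$ contribute less than half of this lower bound. The remaining points therefore project onto a set of measure at least $cM^{-1-\gamma-\alpha/10}\ge M^{-2}$. At these points $\log|Q_b|\le-N^{1-\sigma/2}$. By (3.2), the gap is at most $4e^{-N^{\sigma/2}}\le\frac12e^{-M^\alpha}$. $\square$

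*Counting boxes that are not thin*

Let $b,b'\subset[-N,N]$ have length $d$, with $N$ large, and let $e^{-N}\le\eta\le1$. There is a real polynomial $P(y,\kappa)$ of degree at most $N^4$ such that, on $[0,2\pi]\times[0,\kappa_*]$,
$$\{\operatorname{gap}(b,b')\le\eta\}\subset\{P\ge0\}\subset\{\operatorname{gap}(b,b')\le3d\eta\}.\tag{4.5}$$
Indeed, the gap is the least singular value of $1-U_b\otimes\overline{U_{b'}}$. This matrix is independent of $\varphi$, and extends to an entire function of $(y,\kappa)$ of norm at most $1+e^{2N|y|+C|\kappa|}$. Its Taylor polynomial $A$ of degree $CN$ approximates it within $e^{-N}$. We take $P=4\eta^2\|\operatorname{adj}A\|_{HS}^2-|\det A|^2$.

We also use quantifier elimination [BPR]. A subset of $\mathbb R$ defined by a first order formula, with a fixed number of variables and of polynomials of degree at most $m$, is a union of at most $m^{O(1)}$ intervals.

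Put $p_0=5/(\gamma\sigma)$.

**Lemma 4.4.** *There is an absolute constant $C_0$ such that the following holds for large $M$. If $(\log M)^{p_0}\le N\le M$ and $\theta\ge e^{-2\log^3M}$, then a box of length $M$ contains at most $N^{C_0}$ boxes of length $N$ that are not $\theta$-thin.*

*Proof.* By covariance, it suffices to consider the box $[0,N)$ at the phases $y-2Tn$, for $M$ consecutive values of $n$. By (1.2), these phases are $cM^{-\tau}$-separated modulo $2\pi$.

Fix two disjoint children $b,b'$, of length $d=\lfloor N^\gamma\rfloor$. Take $P$ from (4.5) with $\eta=8e^{-\delta d^\sigma}$, so that $\eta\le e^{-\log^4M}$.

For fixed $\kappa$, we have $U_b\otimes\overline{U_{b'}}=e^{iyG}W$ with $W$ unitary and independent of $y$. The matrix $G$ is diagonal, and its entries have one sign and modulus in $[1,N]$. By first order perturbation theory, the $d^2$ eigenvalues turn monotonically with $y$, at speeds in $[1,N]$. Hence, for every $\kappa$,
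$$|\{y:P(y,\kappa)\ge0\}|\le CN^4\eta.$$

Let $\mathcal Y$ be the set of $y$ for which $P(y,\cdot)\ge0$ on some subinterval of $J$ of length $\theta N^{-7}$. By Fubini, $|\mathcal Y|\le CN^{11}\eta/\theta<M^{-\tau-1}$. By quantifier elimination, $\mathcal Y$ is a union of $N^{O(1)}$ intervals. It therefore contains at most $N^{O(1)}$ of our phases.

For $y\notin\mathcal Y$, the degree bound gives $|\{\kappa\in J:P\ge0\}|\le\theta N^{-2}$. If this holds for all pairs $b,b'$, then by (3.5), outside a set of measure $\theta$, no two disjoint children are bad at the same $z$. The box is then $\theta$-thin, with $\mathcal A=\emptyset$. $\square$

We now fix $\nu$ so that
$$\log\nu>4C_0p_0\gamma^{-1}\log(1/\gamma).\tag{4.6}$$

*Proof of the Proposition.* Let $(\mathrm P_\lambda)$ be the statement of the Proposition, for all $p$ and $\beta$, with $[0,\lambda]$ in place of $[0,\kappa_*]$. It is trivial for $\lambda=0$. Assume it for a multiple $\lambda<\kappa_*$ of $\ell$. We prove $(\mathrm P_{\lambda+\ell})$, working on $J=[\max(0,\lambda-\ell),\lambda+\ell]$.

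*Step 1: pairs of thin boxes.* Let $B_1,B_2$ be $\theta$-thin of large length $M$, with $e^{-M^\gamma}\le\theta\le e^{-\log^3M}$ and $\operatorname{gap}(B_1,B_2;0)\ge M^{-p}$. Then
$$\big|\{\kappa\in J:\operatorname{gap}(B_1,B_2;\kappa)\le e^{-M^\alpha}\}\big|\le3\theta.\tag{4.7}$$
This follows from Lemma 4.3(a). For $\lambda>0$, the set $E^*\subset[\lambda-\ell,\lambda]$ is supplied by $(\mathrm P_\lambda)$. For $\lambda=0$, we take $E^*=[0,M^{-p-1}]$, since the gap is uniformly Lipschitz in $\kappa$.

*Step 2: from children to parent.* Let $B$ have large length $M$, and let $e^{-d^\gamma}\le\theta\le e^{-\log^3M}$. Suppose that $B$ does not have $\nu$ pairwise disjoint children that fail to be $\theta$-thin. We claim that $B$ is $M^3\theta$-thin.

Call a child *thick* if it is not $\theta$-thin. The thick children are covered by $\nu$ intervals of length $3d$.

By (4.3), the bound (4.7) applies at length $d$ to each pair of unrelated thin children. So there is a set $\mathcal Z_0$ of measure at most $4M^2\theta$, containing $\mathcal Z_b$ for every thin child $b$, such that
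$$\operatorname{gap}(b,b';\kappa)>e^{-d^\alpha}\quad\text{for unrelated thin children and }\kappa\in J\setminus\mathcal Z_0.\tag{4.8}$$
By (3.5), for such $\kappa$ the thin children that are bad at a given $z$ are pairwise related. They are thus covered by two intervals of length $3d$. This proves (T1).

For (T2), call a thin child $b'$ a *partner* of a thick child $b$ if the two are bad at a common $z$ on a subset of $J\setminus\mathcal Z_0$ of measure at least $\theta$. By Lemma 4.3(b), each partner has an eigenvalue within $\frac12e^{-d^\alpha}$ of an eigenvalue of a sub-box of $b$ of length $\lfloor d^{\sigma/2}\rfloor$. This occurs on a subset of $J\setminus\mathcal Z_0$ of measure at least $\frac12d^{-2}$.

For each $\kappa$, these sub-boxes have at most $d^2$ eigenvalues in all. By (4.8), each eigenvalue serves at most $4d$ partners. Integrating over $\kappa$, we find that $b$ has at most $8d^5$ partners.

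Let $\mathcal A_B$ be the union of the thick children and their partners. Then $\#\mathcal A_B\le d^8$. For every thick $b$ and every thin $b'$ that is not its partner, add to $\mathcal Z_0$ the set where both are bad at a common $z$. The resulting set $\mathcal Z_B$ has measure at most $5M^2\theta$, and (T2) holds outside it. This proves the claim.

*Step 3: every large box is thin.* Suppose that a box of large length $M$ is not $e^{-\log^3M}$-thin. Define
$$M_0=M,\quad M_{j+1}=\lfloor M_j^\gamma\rfloor,\qquad\theta_0=e^{-\log^3M},\quad\theta_{j+1}=M_j^{-3}\theta_j.$$
Let $k$ be the last index with $M_k\ge(\log M)^{p_0}$. Then
$$M_k\le(\log M)^{2p_0/\gamma},\qquad k\ge\frac{\log\log M}{2\log(1/\gamma)},\qquad\theta_k\ge e^{-2\log^3M}\ge e^{-M_k^\gamma}.$$

Step 2 applies at every level $j<k$. A box of length $M_j$ that is not $\theta_j$-thin therefore has $\nu$ disjoint children that are not $\theta_{j+1}$-thin. We obtain $\nu^k$ disjoint boxes of length $M_k$ that are not $\theta_k$-thin. Lemma 4.4 gives
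$$\nu^k\le(\log M)^{2C_0p_0/\gamma},$$
which contradicts (4.6).

*Step 4: conclusion.* Let $B,B'$ be as in the Proposition, and put $N=\lfloor M^\beta\rfloor$. If their gap is at most $e^{-M^\beta}$, then (L) gives sub-boxes $b\subset B$ and $b'\subset B'$ of length $N$ that are bad at a common $z$. By (3.5), their gap is at most $e^{-N^\alpha}$.

Both sub-boxes are thin by Step 3. At $\kappa=0$ all the matrices are diagonal, so $\operatorname{gap}(b,b';0)\ge M^{-p}$. By (4.7), the set of such $\kappa\in J$ has measure at most $3M^2e^{-\log^3N}$.

The same bound was obtained on each of the preceding intervals $J$, of which there are at most $\kappa_*/\ell$. Summing gives $(\mathrm P_{\lambda+\ell})$. $\square$

## 5. Bounds on Sobolev norms

**Lemma 5.1.** *Let $\|F\|_{\ell^2\to\ell^2}\le1$ and $L\ge1$. Suppose that $|F(m,n)|\le Ce^{-c|m|}$ whenever $|m|\ge2\max(|n|,L)$. Then $\|F\|_{H^s\to H^s}\le C_sL^s$ for $s>0$.*

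*Proof.* Let $\Pi_r$ be the projection onto $|n|\ge r$. For $r\ge L$,
$$\|\Pi_{2r}Ff\|\le\|\Pi_rf\|+Ce^{-cr}\|f\|.$$
The result follows, since $\|f\|_{H^s}^2$ is comparable to $\|f\|^2+\int_0^\infty r^{2s-1}\|\Pi_rf\|^2\,dr$. $\square$

*Proof of the Theorem.* Take $\varphi=y=0$. The free flow preserves $H^s$ norms, so it suffices to bound $U^t$ for $t\in\mathbb Z$. Since $\kappa_*$ is arbitrary and $V$ may be replaced by $-V$, we can assume $\kappa\in[0,\kappa_*]$.

(ii) Let $t$ be large and $|z|=e^{1/t}$. By (3.2), every box of length at least $C(\log t)^{1/\sigma}$ is good at $z$. Apply (3.6) to $\psi=(z-U)^{-1}\delta_n$, on a box of length $|m-n|$ centered at $m$. Since $\|\psi\|\le t$, Cauchy's formula on $|z|=e^{1/t}$ gives
$$|U^t(m,n)|\le Cte^{-8\delta|m-n|}\qquad\big(|m-n|\ge C(\log t)^{1/\sigma}\big).$$
The same bound holds for the adjoint $U^{-t}$. Lemma 5.1, with $L=C'(\log t)^{1/\sigma}$ and $C'$ large, gives (1.4). Bounded times are immediate, as $e^{-i\kappa V}$ is smooth.

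(i) Consider pairs of boxes $B,B'\subset[-20N,20N]$ of length $N$ such that $B$ meets neither $B'$ nor $-B'$. By (1.2), $\operatorname{gap}(B,B';0)\ge cN^{-2\tau}$. Let $\mathcal E_N$ be the set of $\kappa$ for which some such pair is bad at a common point of the unit circle.

By (3.5), (4.5), and the Proposition with $\beta=\sigma/2$, the set $\mathcal E_N$ is covered by $CN^6$ intervals of length at most $e^{-\log^2N}$. Hence $\mathcal E=\limsup_N\mathcal E_N$ has Hausdorff dimension zero.

Fix $\kappa\notin\mathcal E$. Let $|m|$ be large and $|n|\le|m|/2$. Let $B,B'$ be boxes of length $N=\lfloor|m|/10\rfloor$ centered at $m,n$. The sets $\Sigma,\Sigma'$ of points of the unit circle at which they are good then cover the circle.

Represent $U$ as multiplication by a unimodular function $z$ on an $L^2$ space, and let $e_l$ be the image of $\delta_l$. At almost every point, the sequence $\psi(l)=\overline{e_l}$ satisfies $\sum_le^{-\epsilon|l|}|\psi(l)|<\infty$ and $U\psi=z\psi$. Apply (3.6) pointwise and take $L^2$ norms. This gives
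$$\|1_\Sigma(U)\delta_m\|+\|1_{\Sigma'}(U)\delta_n\|\le Ce^{-8\delta N}.$$
As $\Sigma\cup\Sigma'$ is the whole circle,
$$\sup_{t\in\mathbb Z}|U^t(m,n)|\le C_\kappa e^{-c|m|}\qquad(|m|\ge2|n|).\tag{5.1}$$
Lemma 5.1 now gives (1.3).

By (5.1), the orbit of each $\delta_n$ is precompact. The spectrum is therefore pure point, by the RAGE theorem.

Finally, let $U\psi=z\psi$ with $\psi\in\ell^2$ and $\psi(n)\ne0$. For large $|m|$, (3.6) forces $B'$ to be bad at $z$. So $B$ is good at $z$, and (3.6) gives $|\psi(m)|\le Ce^{-c|m|}$. $\square$
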